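\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\R{\mathbb{R}}
\newcommand\Sc{\mathcal{S}}
\newcommand\Oc{\mathcal{O}}
\newcommand\Cc{\mathcal{C}}
\newcommand\Kc{\mathcal{K}}
\newcommand\Pc{\mathcal{P}}
\newcommand\Tc{\mathcal{T}}
\newcommand\pa{\partial}

\title{On stationary splash singularities for two fluids\\ without surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider periodic stationary solutions of the Euler equations for two
irrotational fluids in motion, with gravity and without surface tension. For
all densities $0<\rho_1<\rho_2$ and every ratio of the velocities at infinity,
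we show that the branch of waves issuing from the flat interface comes
arbitrarily close to a splash. It accumulates at a weak solution whose
interface touches itself and traps a bubble. The contact is either a tangency
of two $C^2$ arcs or a stagnation point with a corner of $120^\circ$.
\end{abstract}

\section{Introduction}

This paper is concerned with stationary interfaces between two perfect fluids
that touch themselves. A curve $\Sc$, with unit normal $n$ and curvature $K$,
divides the plane into an upper region $\Omega_1$ and a lower region
$\Omega_2$. These are filled with fluids of constant densities $\rho_j$, whose
velocities and pressures satisfy
\begin{subequations}\label{euler}
\begin{align}
\rho_j(v^j\cdot\nabla)v^j=-\nabla p^j-g\rho_je_2\quad&\text{in }\Omega_j,\\
\nabla\cdot v^j=\nabla^\perp\cdot v^j=0\quad&\text{in }\Omega_j,\\
v^j\cdot n=0,\qquad p^1-p^2=-\sigma K\quad&\text{on }\Sc .
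\end{align}
\end{subequations}
Here $g$ is the gravity and $\sigma\ge0$ the surface tension. We take the
solutions $2\pi$-periodic in $x$ (other periods amount to a change of $g$) and
ask that
\[
v^1\to(U_1,0)\ \text{ as }y\to+\infty,\qquad v^2\to(U_2,0)\ \text{ as }y\to-\infty .
\]
The case $U_1=U_2$ describes a wave that travels through two fluids at rest.

In the evolution problem, the surface of a single fluid can touch itself in
finite time \cite{CCFGG}, while a second fluid prevents this as long as the
solution stays regular \cite{FIL,CS}. Stationary splashes were studied by
C\'ordoba, Enciso and Grubic, who obtained almost-splash interfaces for two
fluids in \cite{CEG1} and touching ones in \cite{CEG2}. Following \cite{AAW},
they perturb Crapper's capillary waves. They therefore need a suitably chosen
$\sigma>0$, and both $\rho_1$ and $g$ must be small. They also take $U_1=0$, in
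which case the maximum principle leaves the upper fluid at rest. For $\sigma>0$
and general densities, self-intersection is one of several alternatives in the
global bifurcation theorem of Ambrose, Strauss and Wright \cite{ASW}. For
$\sigma=0$ there are touching waves with constant vorticity \cite{HW,CH}, but a
single irrotational fluid cannot even overhang \cite{Toland}.

Our goal is to show that, once both fluids move, one can dispense with surface
tension and with all the smallness assumptions. This question has a long
history. Meiron and Saffman \cite{MS} computed overhanging interfacial gravity
waves, and later work \cite{GP,MaS} suggests that the branch ends when a neck
closes and cuts off a bubble. The global branches of Amick and Turner \cite{AT}
and Sun \cite{Sun} consist of graphs, so they stop at the latest at a vertical
tangent. Chen, Walsh and Wheeler \cite{CWW} proved that a vertical tangent does
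develop along a branch of bores.

Given $r_0>0$, let us call a smooth embedded curve an {\em $\eta$-splash
curve}\/ if it has two points at distance less than $\eta$ such that the arc and
the chord joining them enclose a disc of radius $r_0$. The radius will not
depend on $\eta$. In particular the chord-arc ratio is $O(\eta)$, as
in~\cite{CEG1}.

\begin{theorem}\label{T.almost}
Let $\sigma=0$. Fix any densities $0<\rho_1<\rho_2$, any $g>0$ and any nonzero
value of $U_1/U_2$. There are $r_0>0$ and a connected set of smooth solutions
of \eqref{euler}, bifurcating from a flat interface, which for every $\eta>0$
contains a solution whose interface is an $\eta$-splash curve. Apart from the
flat one, these solutions have minimal period $2\pi$, and their speeds $|U_2|$
lie between two positive constants.
\end{theorem}

The hypotheses cannot be relaxed. If one fluid has zero density or is at rest,
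we are back to a single fluid. If $g(\rho_2-\rho_1)\le0$, there are no waves at
all (Remark~\ref{R.sign}).

Our second result says that one can reach $\eta=0$. By a {\em weak solution}\/
we mean a density $\rho$ with values $\rho_1,\rho_2$, a bounded velocity $v$
and a locally bounded pressure $p$ such that
\begin{equation}\label{weak}
\nabla\cdot v=\nabla\cdot(\rho v)=0,\qquad
\nabla\cdot(\rho v\otimes v)+\nabla p=-g\rho e_2
\end{equation}
in the sense of distributions. Away from the interface, $\rho$ must be locally
constant and $v$ irrotational.

\begin{theorem}\label{T.splash}
A sequence of the solutions in Theorem~\ref{T.almost} converges to a weak
solution whose interface has finite length per period and is of class $C^2$
away from one horizontal line. This interface touches itself at a point $z_*$
and traps a bubble of positive area, in which the fluid is at rest. Moreover,
one of the following holds:
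\begin{enumerate}
\item[(i)] The interface consists near $z_*$ of two $C^2$ arcs, tangent at $z_*$.
\item[(ii)] The velocity is $O(|z-z_*|^{1/2})$, and on the side of $z_*$
opposite to the bubble the pinched fluid fills a corner of $120^\circ$.
\end{enumerate}
\end{theorem}

We do not decide between (i) and (ii), although the computations point to~(ii).
Nor do we prove that there is only one contact point per period, which is part
of the definition of a splash in \cite{CEG1}. We do show that the neck does not
close along a segment (Remark~\ref{R.splat}).

There is no explicit solution to perturb, so the proof is global. We write the
problem as an equation of Nekrasov type for the tangent angle $\theta$, in a way
that allows for overhanging, and obtain a noncompact branch on which
$|\theta|<\pi$. The main point is that this bound alone gives a Harnack
inequality for the kinetic energy across the interface, and then an estimate for
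the curvature. Hence the waves can degenerate only if a neck closes or if both
fluids stagnate at one point. The importance of such stagnation points was
recognized in \cite{CWW}. We study them with the monotonicity formula of
V\u{a}rv\u{a}ruc\u{a} and Weiss \cite{VW} and find that they too force a neck to
close. The logarithmic cutoff in the curvature estimate is borrowed from the
proof of De Giorgi's conjecture in the plane \cite{GG}. The branch is
constructed in Section~\ref{S.setup}, and Theorems~\ref{T.almost}
and~\ref{T.splash} are proved in Sections~\ref{S.almost} and~\ref{S.splash}.

\section{Setting up the problem}\label{S.setup}

\subsection{The stream function formulation}

From now on $\sigma=0$, and we write $z=x+iy$ and
$\nabla^\perp=(-\pa_y,\pa_x)$. Set
\[
G:=2g(\rho_2-\rho_1),\qquad
\lambda:=\frac{\rho_1U_1^2+\rho_2U_2^2}{G},\qquad
m_j:=\frac{\rho_jU_j^2}{G\lambda}.
\]
The numbers $m_1,m_2>0$ are fixed by the data and add up to $1$, while $\lambda$
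is unknown. We look for
\begin{equation}\label{vp}
v^j=\operatorname{sgn}(U_j)\sqrt{G/\rho_j}\,(u_y,-u_x),\qquad
p^j=-\tfrac G2E-g\rho_jy,\qquad E:=|\nabla u|^2 .
\end{equation}
Let $E_j$ be the trace of $E$ on $\Sc$ from $\Omega_j$. With a suitable origin
for $y$, the system \eqref{euler} becomes the following.

\begin{problem}\label{P}
Find $\lambda>0$, a smooth embedded periodic curve $\Sc$ and a periodic function
$u$, harmonic in each $\Omega_j$, such that $u-\sqrt{\lambda m_j}\,y$ is bounded
in $\Omega_j$ and
\begin{equation}\label{jump}
u=0,\qquad E_1-E_2=y\qquad\text{on }\Sc .
\end{equation}
\end{problem}

Then $u>0$ in $\Omega_1$ and $u<0$ in $\Omega_2$. The function $W:=u_y+iu_x$ is
the derivative of a conformal map of $\Omega_j$ onto a half-plane, so we can
write $W=\sqrt E\,e^{-i\theta}$. The angle $\theta$ is harmonic in each
$\Omega_j$, where we also call it $\theta_j$. It is continuous across $\Sc$, on
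which it is the tangent angle. The Cauchy--Riemann equations read
\begin{equation}\label{CR}
\nabla E=2E\,\nabla^\perp\theta .
\end{equation}
Let $s$ be the arc length and let $n$ point into $\Omega_1$. Differentiating
\eqref{jump} gives
\begin{equation}\label{trans}
E_2\,\pa_n\theta_2-E_1\,\pa_n\theta_1=\tfrac12\sin\theta\qquad\text{on }\Sc .
\end{equation}
Since $E\nabla\theta$ is divergence free in each $\Omega_j$, it follows that
\begin{equation}\label{var}
\int E\,\nabla\theta\cdot\nabla\varphi=\frac12\int_\Sc\varphi\sin\theta\,ds
\end{equation}
for every compactly supported Lipschitz function $\varphi$.

Let $\Sigma:=\{0<x<\pi\}$, whose two sides we call the {\em axes}. A solution is
a {\em monotone wave}\/ if $u$ is even in $x$ and $0<\theta<\pi$ on
$\Sc\cap\Sigma$, with $\theta=0$ on the axes. In this case the arc
$\Sc^+:=\Sc\cap\overline\Sigma$ is a graph over the $y$-axis, which rises from
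the trough $z_t=iy_t$ to the crest $z_c=\pi+iy_c$. By the maximum principle,
\begin{equation}\label{mono}
|\theta|<\pi\ \text{ in }\R^2,\qquad \theta>0\text{ and }u_x<0\ \text{ in }\Sigma,
\qquad u_y>0\ \text{ on the axes}.
\end{equation}
The map $u(x,y)\mapsto-u(\pi-x,-y)$ preserves monotone waves. It exchanges the
two fluids, and the crest with the trough.

\subsection{The global branch}

Let $X$ be the space of odd $2\pi$-periodic functions of class $C^{1/2}$. For
$\theta\in X$ with $\int_{-\pi}^\pi\cos\theta>0$, define the symmetric periodic
curve
\[
Z_\theta(\alpha):=2\pi\Big(\int_{-\pi}^{\pi}\cos\theta\Big)^{-1}
\int_0^\alpha e^{i\theta},
\]
and let $\Oc\subset X$ be the open set where $Z_\theta$ is defined and
injective. Given $\theta\in\Oc$, let $h_j$ be harmonic in $\Omega_j$ and zero on
the curve, with $h_j-y$ bounded. Consider the linear problem of finding a
bounded, continuous, periodic function $\vartheta$, odd in $x$ and harmonic in
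each $\Omega_j$, such that
\[
m_2|\nabla h_2|^2\pa_n\vartheta_2-m_1|\nabla h_1|^2\pa_n\vartheta_1=\tfrac12\sin\theta
\]
on the curve. The coefficients are positive and of class $C^{1/2}$. The solution
is unique by the maximum principle and Hopf's lemma in $\Sigma$. It exists by the
Schauder estimates \cite{ADN} and the method of continuity, starting from the
coefficients $1,1$, for which it is a single layer potential.

Put $\Tc(\theta):=\vartheta\circ Z_\theta$. Pulling back to a fixed curve, one
sees that the solution operator depends continuously on $Z_\theta\in C^{1,1/2}$.
So $\Tc:\Oc\to C^{1,1/2}$ is continuous, and
$\Tc(\theta)=\frac12|D|^{-1}\theta+o(\|\theta\|_X)$.

\begin{problem}\label{P2}
Find $\nu>0$ and $\theta\in\Oc$ such that $\theta=\nu\,\Tc(\theta)$.
\end{problem}

Solutions are smooth by bootstrapping. If we set $\lambda:=1/\nu$ and
$u:=\sqrt{\lambda m_j}\,h_j$, the angle of $u$ is $\nu\vartheta$, so
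\eqref{trans} holds. After a vertical translation we obtain a solution of
Problem~\ref{P}.

\begin{proposition}\label{P.branch}
Problem~\ref{P2} has a connected set of solutions $\Cc$, made up of $(2,0)$ and
of monotone waves, that is not relatively compact in $(0,\infty)\times\Oc$.
\end{proposition}

\begin{proof}
The map $\Tc:\Oc\to X$ is locally compact, and the characteristic values
$\nu=2k$ of $\frac12|D|^{-1}$ are simple. Let $\Kc$ be the component containing
$(2,0)$ of the closure in $\R\times\Oc$ of the solutions with $\theta\ne0$. By
Rabinowitz's theorem \cite{Rab}, either $\Kc$ is not compact or it contains
$(2k,0)$ for some $k\ge2$. Clearly $\nu>0$ on $\Kc$, and the topologies of $X$
and $C^1$ agree on $\Kc$. Let $\Pc$ be the $C^1$-open set defined by
\[
0<\theta<\pi\ \text{ on }(0,\pi),\qquad \theta'(0)>0>\theta'(\pi).
\]
The shift $\alpha\mapsto\alpha+\pi$ preserves the equation and maps $\Pc$ onto
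$-\Pc$.

We claim that a nonzero solution with $0\le\theta\le\pi$ on $(0,\pi)$ belongs to
$\Pc$. If $\theta$ took the value $0$ or $\pi$ in $(0,\pi)$, then by Hopf's lemma
the two terms on the left of \eqref{trans} would have the same strict sign, while
the right side would vanish. If $\theta'(0)=0$, then $\nabla\theta_j=0$ at the
trough. As $\theta_j$ is harmonic and vanishes on the axis, also
$\pa_x^2\theta_j=\pa_y^2\theta_j=0$ there. Serrin's corner lemma \cite{Serrin}
then gives $\pa_{xy}\theta_1>0>\pa_{xy}\theta_2$. This contradicts the derivative
of \eqref{trans} along $\Sc$, which reads
$E_2\pa_{xy}\theta_2=E_1\pa_{xy}\theta_1$. The crest is treated in the same way.

If nonzero solutions tend to $(2k,0)$, then along a subsequence
$\theta/\|\theta\|_X$ tends in $C^1$ to a nonzero multiple of $\sin k\alpha$. So
they eventually lie in $\pm\Pc$ if $k=1$, and never if $k\ge2$. Therefore the
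subset of $\Kc$ formed by $(2,0)$ and the points with $\theta\in\pm\Pc$ is open
and closed, and it must be all of $\Kc$. Thus $\Kc$ is not compact. We obtain
$\Cc$ by shifting the elements of $\Kc$ that lie in $-\Pc$.
\end{proof}

\section{Proof of Theorem~\ref{T.almost}}\label{S.almost}

In this section we estimate an arbitrary monotone wave. The constants $C,c>0$
depend only on $m_1$. A central role is played by the function
\[
\ell:=E_1+E_2\ \ge\ |y|\qquad\text{on }\Sc .
\]
It scales like a length under the dilations $u\mapsto r^{-3/2}u(x_0+r\,\cdot)$,
$x_0\in\R$, which preserve \eqref{jump}.

\subsection{A Harnack inequality and global bounds}

\begin{lemma}\label{L.harnack}
For all $z,z'\in\R^2$, and with either trace at points of $\Sc$,
\[
E(z')\le C\big(E(z)+|y(z)|+|z-z'|\big).
\]
In particular, $E(z')\le C(\ell(z)+|z-z'|)$ if $z\in\Sc$.
\end{lemma}

\begin{proof}
After a translation and a dilation we can assume that $x(z)=0$ and
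$|y(z)|+|z-z'|=1$. Let $\chi$ be the indicator function of $\Omega_1$. By
\eqref{jump}, $\Pi:=E-y\chi$ is locally Lipschitz across $\Sc$, and by \eqref{CR}
\[
\nabla\Pi=2E\,\nabla^\perp\theta-\chi e_2 .
\]
Set $f:=\log\max\{\Pi,6\}$. In $B_3$ we have $|E-\Pi|\le3$, so
$3\le E\le\frac32\Pi$ where $\Pi>6$. There
\[
\nabla f\cdot\nabla^\perp\theta=\frac{\Pi}{2E}|\nabla f|^2+\frac{\chi f_y}{2E}
\ge\frac13|\nabla f|^2-\frac16|\nabla f| .
\]
Consequently
\begin{equation}\label{jac}
|\nabla f|^2\le6\,\nabla f\cdot\nabla^\perp\theta+1\qquad\text{a.e.\ in }B_3 .
\end{equation}
If $\zeta$ is a cutoff function, integration by parts gives
\[
\int\zeta^2\,\nabla f\cdot\nabla^\perp\theta
=\int\theta\,\nabla^\perp f\cdot\nabla\zeta^2
\le2\pi\int\zeta|\nabla\zeta||\nabla f| .
\]
Hence $\int_{B_2}|\nabla f|^2\le C$, and there is a radius $r\in(1,2)$ such that
the oscillation of $f$ on $\pa B_r$ is at most $C$.

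For $k\ge k_0:=\max_{\pa B_r}f$, let $A_k:=B_r\cap\{f>k\}$ and
$I(k):=\int_{A_k}(f-k)$. The Jacobian in \eqref{jac} has zero integral over $A_k$,
so $\int_{A_k}|\nabla f|\le|A_k|$. The Sobolev inequality then gives
$I\le C|A_k|^{3/2}=C(-I')^{3/2}$. Thus $I(k_0)\le C$, and $I$ vanishes for
$k\ge k_0+C$. The same argument applies to the sublevel sets. So the oscillation
of $f$ in $B_r$ is at most $C$, which proves the lemma.
\end{proof}

\begin{lemma}\label{L.bounds}
We have $c\le\lambda\le C$ and $E\le C$, as well as $E_1(z_c)\ge c$ and
$E_2(z_t)\ge c$. Moreover, $|y|\le C$ on $\Sc$, and the length of $\Sc^+$ is at
most $C$.
\end{lemma}

\begin{proof}
Let $H:=y_c-y_t$ and $a:=\sqrt{\lambda m_1}$, and define $y_1$ by
$u=a(y-y_1)+o(1)$ as $y\to+\infty$. We use the following form of Harnack's
inequality. If a bounded, nonnegative, $2\pi$-periodic harmonic function in a
half-plane vanishes at a boundary point, then its normal derivative there is at
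least half its mean. We apply this to $u/a-(y-y_c)$ in $\{y>y_c\}$. We also apply
it to $y-y_t-u/a$ in $\Omega_1$, mapped onto a half-plane by $a^{-1}\int W\,dz$.
This gives
\[
\frac{\sqrt{E_1(z_c)}}a\ge1+\frac{y_c-y_1}2\ge1,\qquad
\frac a{\sqrt{E_1(z_t)}}\ge1+\frac{y_1-y_t}2\ge1 .
\]
Hence $E_1(z_t)\le\lambda m_1\le E_1(z_c)$ and $E_1(z_c)\ge(1+H)E_1(z_t)$. The
symmetric inequalities hold for $E_2$. By \eqref{jump},
\begin{equation}\label{height}
H=E_1(z_c)-E_1(z_t)+E_2(z_t)-E_2(z_c)\ge\frac{\lambda H}{1+H},
\end{equation}
so $\lambda\le1+H$. On the other hand,
$\int_{\Sc^+}\sqrt{E_j}\,ds=\pi\sqrt{\lambda m_j}$, and therefore
\[
cH^{3/2}\le\int_{\Sc^+}\sqrt{|y|}\,ds\le\pi\sqrt{2\lambda}.
\]
It follows that $\lambda$ and $H$ are bounded, and so is $|y|$ on $\Sc$.
Lemma~\ref{L.harnack} with $z=z_t$ bounds $E$ on $\Sc$, and the maximum principle
bounds it everywhere.

Next take $\zeta$ compactly supported in $\Sigma$ and $\varphi=\zeta^2/\theta$ in
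\eqref{var}. We get
\begin{equation}\label{stab}
\int_\Sc\frac{\sin\theta}\theta\,\zeta^2\,ds\le2\int E|\nabla\zeta|^2 .
\end{equation}
Choose $\zeta$ supported in the box $Q:=\Sigma\cap\{y_t-1<y<y_c+1\}$, with bounded
gradient, and equal to a fixed bump function of $x$ for $y_t\le y\le y_c$. As
$\sin\theta\ge\theta\cos\theta$, the left side is at least
$\int_\Sc\zeta^2dx=c$. In $Q$ we have $|u|\le\sqrt\lambda\,(H+1)$, so
$\int_QE\le C\lambda$ by the coarea formula. Thus $\lambda\ge c$.

It remains to bound the length. On $(0,\pi)$ we have
$1\le(2+\pi)\frac{\sin\theta}\theta-\cos\theta$. Also
$\int_\Sc\zeta^2dx=\int_{\Omega_2}\pa_y\zeta^2$. So \eqref{stab} yields
\begin{equation}\label{length}
\int_\Sc\zeta^2\,ds\le C\int\big(E|\nabla\zeta|^2+|\nabla\zeta^2|\big).
\end{equation}
For each dyadic $r\le C$, consider the points of $\Sc^+$ whose distance to the set
$\{0,\pi\}$ lies in $[r,2r)$. Those with $\ell\ge r/10$ have length at most
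$C\sqrt r$, because the measure $\Delta|u|\ge\sqrt\ell\,ds$ gives mass at most
$Cr$ to a disc of radius $2r$. The others have $|y|<r/10$. They can be covered by
boundedly many discs of radius $r/4$, centered at such points, whose doubles lie
in $\Sigma$. On these doubles $E\le Cr$ by Lemma~\ref{L.harnack}, so
\eqref{length} bounds their length by $Cr$. We conclude by summing over $r$.
\end{proof}

\begin{remark}\label{R.sign}
The comparison between the highest and lowest points that led to \eqref{height}
does not use monotonicity. For a general sign of $G$ it shows that $GH>0$ for
every smooth solution that is not flat.
\end{remark}

\subsection{The curvature estimate}

We begin with a local estimate that allows one of the fluids to form an
arbitrarily thin layer.

\begin{lemma}\label{L.schauder}
Let $A\ge1$. Suppose that $u$ is smooth and harmonic on either side of a curve
$\Sc\ni0$ in $B_1$, with $u=0$ and $E_1-E_2=a+by$ on $\Sc$, where $|b|\le A$.
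Assume that $E\le A$ and $|\theta|\le\pi$ in $B_1$, and that $|K|\le A$ and
$\ell\ge1/A$ on $\Sc$. If $E_j(0)\ge1/A$, then the arc of $\Sc$ through $0$ cuts
off from $B_\delta$ a half-disc $D\subset\Omega_j$ in which $E\ge\delta$ and
$\|\theta\|_{C^{1,1/2}(D)}\le1/\delta$. Here $\delta>0$ depends only on $A$.
\end{lemma}

\begin{proof}
Say $j=1$. In this proof the constants depend on $A$. Let $\gamma$ be the arc
through $0$. The arcs of $\Sc$ have bounded curvature and do not cross. So those
that come close to $\gamma$ near $0$ are graphs over the tangent at $0$, with
bounded second derivatives. For $z\in\gamma$ near $0$, let $d_i=d_i(z)$ be the
width of the layer of $\Omega_i$ adjacent to $\gamma$, truncated at a small
constant. A positive function $d$ with bounded second derivative satisfies
$|d'|\le C\sqrt d$. Hence the width stays comparable to $d_i$ over a length
$c\sqrt{d_i}$. Since $u$ is bounded and vanishes on both sides of the layer,
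\begin{equation}\label{thin}
|u|\le Ce^{-c/\sqrt{d_i}}\quad\text{in this layer, within distance $d_i$ of }z .
\end{equation}
By the boundary gradient estimate, $E_i(z)$ obeys a bound of the same form.
Therefore $d_1\ge c$ near $0$. The Schauder estimate for the Dirichlet problem
then bounds $u$ in $C^{1,1/2}$ on a half-disc $D\subset\Omega_1$, and $E\ge c$ in
$D$ if $D$ is small.

Now dilate the disc of radius $cd_2(z)$ about $z$, which meets no arc other than
$\gamma$, to unit size. There $E_1$ and $E_2$ are bounded in $C^{1/2}$. The
harmonic functions $\theta_1,\theta_2$ agree on $\gamma$ and satisfy
\eqref{trans}, with a bounded multiple of $\sin\theta$ on the right. The
coefficients are nonnegative and their sum is at least $1/A$, so the Schauder
estimates for this transmission problem are uniform. (Indeed, for a flat
interface and frozen coefficients, reflection turns it into a Dirichlet problem
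for $\theta_1-\theta_2$ and a Neumann problem for $E_1\theta_1+E_2\theta_2$.)
Thus $\theta$ is bounded in $C^{1,1/2}$, and the dilated arc in $C^{2,1/2}$.

We combine this with \eqref{thin} and the Dirichlet estimate. In the original
variables, the $C^{1,1/2}$ norm of $E_2$ on the arc of length $cd_2$ about $z$ is
at most $Cd_2^{-N}e^{-c/\sqrt{d_2}}\le Cd_2$, for some fixed $N$. These local
bounds give a $C^{1,1/2}$ bound for $E_2$ on $\gamma$ near $0$. The harmonic
function $\log E$ in $D$ has boundary values $\log(E_2+a+by)$ on $\gamma$. So it
is bounded in $C^{1,1/2}$ on a smaller half-disc, and so is its conjugate
$-2\theta$.
\end{proof}

\begin{proposition}\label{P.curv}
We have $|K|\le C/\ell$ on $\Sc$. Moreover, let $z\in\Sc$ be a point where
$E_j\ge\epsilon\ell$. Then $\Omega_j$ contains a disc of radius
$c_\epsilon\ell(z)$ tangent to $\Sc$ at $z$. Along the normal into $\Omega_j$, at
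distance $t\le c_\epsilon\ell(z)$ from $z$, we have
$|u|\ge c_\epsilon\sqrt{\ell(z)}\,t$.
\end{proposition}

\begin{proof}
Let $|K|\ell$ attain its maximum at $z_0$. Put $\ell_0:=\ell(z_0)$ and
$\delta:=1/|K(z_0)|$, and suppose that $\delta/\ell_0$ is small. By
Lemma~\ref{L.harnack}, in $B_{c\ell_0}(z_0)$ we have $E\le C\ell_0$, and
$\ell\ge c\ell_0$ on $\Sc$. Hence $|K|\le C/\delta$ there. So
Lemma~\ref{L.schauder} applies to $u(z_0+\delta z)/(\delta\sqrt{\ell_0})$, on a
side where $E_j(z_0)\ge\ell_0/2$. The gradient of the rescaled angle has modulus
at least $1$ at the origin and is H\"older continuous, so
\[
\int_{B_\delta(z_0)}E|\nabla\theta|^2\ge c\,\ell_0 .
\]
On the other hand, \eqref{var} with $\varphi=\theta\zeta^2$ gives
\[
\int E|\nabla\theta|^2\zeta^2\le4\pi^2\int E|\nabla\zeta|^2+\pi\int_\Sc\zeta^2\,|dy| .
\]
Let $\zeta$ be the logarithmic cutoff that equals $1$ in $B_\delta(z_0)$ and
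vanishes outside the disc of radius $\sqrt{\delta\ell_0}$. Since $y$ is monotone
on each half period of $\Sc$, the right side is at most
$C\ell_0/\log(\ell_0/\delta)+C\sqrt{\delta\ell_0}$. This is a contradiction unless
$\delta\ge c\ell_0$, which proves the first assertion. The rest follows from
Lemma~\ref{L.schauder} at the scale $c\ell(z)$.
\end{proof}

The constants in Lemma~\ref{L.harnack} and Proposition~\ref{P.curv} are unchanged
by the dilations above. The next lemma rules out small bubbles.

\begin{lemma}\label{L.disc}
There is $r_1>0$, depending only on $m_1$, such that $\Omega_1$ contains the disc
of radius $r_1$ tangent to $\Sc$ at the trough. The same holds for $\Omega_2$ at
the crest.
\end{lemma}

\begin{proof}
We know that $E_2(z_t)\ge2c_0$ for some constant $c_0>0$. If $|y_t|\le c_0$, then
$E_1(z_t)\ge c_0$, and Proposition~\ref{P.curv} applies. Otherwise
$\ell\ge c_0/2$ at heights $y\le y_t+c_0/2$, so that
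$\frac d{dy}(1-\cos\theta)=K\le C$ on this part of $\Sc^+$. At these heights the
curve thus stays outside the lower half of a tangent disc of fixed radius, and
that half contains a smaller tangent disc.
\end{proof}

\subsection{Limits and stagnation points}

Take any sequence of monotone waves $(\lambda_k,\Sc_k,u_k)$. By
Lemma~\ref{L.bounds} we can pass to a subsequence along which
$\lambda_k\to\lambda>0$ and $u_k\to u$ locally uniformly, and the constant speed
parametrizations of $\Sc_k$ converge uniformly. From now on $\Sc$, $\Sc^+$, $z_t$
and $z_c$ refer to the limit curve. The function $u$ vanishes on $\Sc$. In each
component of $\R^2\setminus\Sc$ it is harmonic and does not change sign. It is
positive in the component that contains $\{y>y_c\}$ and negative in the one that
contains $\{y<y_t\}$. We say that the limit has a {\em contact}\/ if $\Sc^+$ meets
the axes at a point other than $z_t$ and $z_c$.

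\begin{lemma}\label{L.blowup}
Suppose that $z_k\in\Sc_k^+$, $z_k\to z_*$ and $\ell_k(z_k)\to0$. Then
$y(z_*)=0$, $z_*\ne z_t,z_c$ and $|\nabla u|^2\le C|z-z_*|$. Let $u_0$ be any
locally uniform limit of $r_i^{-3/2}u(z_*+r_i\,\cdot)$ with $r_i\to0$. Then:
\begin{enumerate}
\item[(a)] The components of $\{u_0\ne0\}$ are sectors of $120^\circ$ with vertex
$0$.
\item[(b)] If a side of a positive sector lies in $\{y\le0\}$, then a negative
sector is adjacent to it. If a side of a negative sector lies in $\{y\ge0\}$, then
a positive sector is adjacent to it.
\item[(c)] Every limit point of the curves $(\Sc-z_*)/r_i$ in $\{y>0\}$ lies on a
side of a positive sector, and every one in $\{y<0\}$ on a side of a negative
sector.
\end{enumerate}
If all the limits $u_0$ vanish identically, then $z_*+it\notin\Sc$ and
$u(z_*+it)=0$ for small $t>0$.
\end{lemma}

\begin{proof}
Since $|y|\le\ell_k$, we have $y(z_*)=0$. Lemma~\ref{L.harnack} gives
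$E_k\le C|z-z_*|+o(1)$. By the lower bounds in Lemma~\ref{L.bounds}, $z_*$ is
neither the trough nor the crest.

Use polar coordinates centered at $z_*$, and let $\chi$ be the indicator function
of the upper fluid. A smooth solution satisfies
\[
\int_{B_r}E=\int_{\pa B_r}uu_r,\qquad
3\int_{B_r}y\chi=r\int_{\pa B_r}\big(E-2u_r^2+y\chi\big).
\]
The second identity follows from \eqref{jump} and the divergence theorem for the
field $(E+y\chi)(z-z_*)-2ru_r\nabla u$. Together they give the monotonicity
formula
\[
\frac d{dr}\Big[\frac1{r^3}\int_{B_r}(E+y\chi)-\frac3{2r^4}\int_{\pa B_r}u^2\Big]
=\frac2{r^3}\int_{\pa B_r}\Big(u_r-\frac{3u}{2r}\Big)^2 .
\]
For $u_k$ and each fixed $r$, the bracket is at most $C+o(1)$ in absolute value.
So the limit satisfies $\int_{B_1}r^{-3}(u_r-\frac{3u}{2r})^2<\infty$. This
integral is scale invariant, so $u_0$ is homogeneous of degree $3/2$. As $u_0$ is
harmonic where it is nonzero, (a) follows.

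By a diagonal argument, $u_0$ is the limit of the smooth solutions
$w_i:=r_i^{-3/2}u_{k_i}(z_*+r_i\,\cdot)$. We can arrange that their interfaces have
the same limit points as $(\Sc-z_*)/r_i$, and that they satisfy
$E\le C(1+|z|)$. Where $y>0$ on the interface we have $E_1\ge y$, and where $y<0$
we have $E_2\ge|y|$. So (c) follows from Proposition~\ref{P.curv}.

To prove (b), take a disc in the positive sector that is tangent to the given side
at a point $z_0\neq0$. The largest concentric discs contained in $\{w_i>0\}$
converge to it, since $u_0$ is not positive and harmonic in any larger disc. They
touch the interface at points that tend to $z_0$, where $E_1\ge c$ by Hopf's
lemma. As $y(z_0)\le0$, we get $E_2=E_1-y\ge c/2$ at these points for large $i$. By
Proposition~\ref{P.curv}, $u_0<0$ just across the side. The other case is
symmetric.

Finally, assume that every $u_0$ vanishes. By (c), the cone
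$\{y>|z-z_*|/10\}$ does not meet $\Sc$ near $z_*$. There $u$ is harmonic and does
not change sign. The opening $\omega$ of the cone exceeds $2\pi/3$. If $u$ were
not zero, a barrier would give $|u(z_*+it)|\ge ct^{\pi/\omega}$, which contradicts
$|u|\le C|z-z_*|^{3/2}$.
\end{proof}

\begin{proposition}\label{P.nostag}
If the limit has no contact, then $\ell_k\ge c_1$ on $\Sc_k$ for some $c_1>0$
independent of $k$.
\end{proposition}

\begin{proof}
Otherwise Lemma~\ref{L.blowup} applies along a subsequence. As there is no
contact, $z_*\in\Sigma$. So $\pa_xu_0\le0$ in the whole plane by \eqref{mono}.
Consider the side at which a sector ends when it is traversed counterclockwise.
The sign of $\pa_xu_0$ shows that this side lies in $\{y\le0\}$ if the sector is
positive, and in $\{y\ge0\}$ if it is negative. By (b), every sector is therefore
followed by one of the opposite sign. This is impossible, because three sectors
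fill the plane. Hence every $u_0$ vanishes, and $u(z)=0$ at some point
$z\in\Sigma\setminus\Sc$.

A small disc about $z$ lies in the same fluid, say the upper one, for infinitely
many $k$. By \eqref{mono}, so does the horizontal band that joins this disc to the
axis $x=0$. The band is thus disjoint from $\Sc$, and it reaches the axis above
$z_t$. Since there is no contact, the part of the axis above $z_t$ does not meet
$\Sc$. So $z$ is in the component that contains $\{y>y_c\}$, where $u>0$. This is
a contradiction.
\end{proof}

We can now finish the proof of Theorem~\ref{T.almost}. Suppose that no limit of
waves in $\Cc$ has a contact. By Propositions~\ref{P.curv} and~\ref{P.nostag} and
Lemma~\ref{L.bounds}, any sequence in $\Cc$ has a subsequence with bounded
curvature and length, along which $\nu$ converges in $(0,\infty)$. So the tangent
angles converge in $X$ along a further subsequence. The limit angle is continuous
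and takes values in $[0,\pi]$ on $(0,\pi)$. Hence $y$ is monotone along $\Sc^+$,
and any subarc on which it is constant is a straight segment, so $\Sc^+$ is a
simple arc. It meets the axes only at its endpoints, so the whole curve is
injective. Thus $\Cc$ is relatively compact in $(0,\infty)\times\Oc$, contrary to
Proposition~\ref{P.branch}.

Therefore some sequence in $\Cc$ has a limit with a contact. By symmetry we can
assume that there are points $z_k\in\Sc^+_k$ that tend to a point $z_*\ne z_t$ of
the axis $x=0$. By Lemma~\ref{L.disc}, $y(z_*)\ge y_t+2r_1$. The point $z_k$ and
its mirror image $-\bar z_k$ both lie on $\Sc_k$, and their distance tends to zero.
For large $k$, the arc and the chord joining them enclose the disc of radius
$r_0:=r_1/2$ tangent at the trough. So $\Sc_k$ is an $\eta$-splash curve for
large $k$. The minimal period of a monotone wave is $2\pi$, and the bounds on the
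speed are those on $\lambda$. \qed

\section{Proof of Theorem~\ref{T.splash}}\label{S.splash}

Consider the sequence just found. The limit curve $\Sc$ has finite length per
period, so it has measure zero. The gradients $\nabla u_k$ are bounded, and they
converge locally uniformly off $\Sc$. Along a subsequence, each component of
$\R^2\setminus\Sc$ is eventually occupied, on compact subsets, by one fixed fluid.
Hence the densities, and the velocities and pressures given by \eqref{vp},
converge almost everywhere and are locally bounded. We can then pass to the limit
in \eqref{weak}.

Near any point where $\ell_k$ stays bounded below, Proposition~\ref{P.curv} and
Lemma~\ref{L.schauder} show that the arcs of $\Sc_k$ converge in $C^2$. This is
the case at all points with $y\ne0$. The disc of Lemma~\ref{L.disc} lies in a
bounded component of $\R^2\setminus\Sc$. There $u$ is harmonic with zero boundary
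values, so the fluid is at rest. This component is the bubble.

Now let $z_*$ be the highest point of $\Sc$ on the axis $x=0$, so that $u>0$ on
the axis above $z_*$. Take $z_k\in\Sc_k^+$ tending to $z_*$. After passing to a
subsequence, $\ell_k(z_k)$ converges.

Suppose first that its limit is positive. Then $\Sc^+$ is a $C^2$ arc near $z_*$
and lies in $\{x\ge0\}$, so $\theta(z_*)=\pi/2$. This arc and its mirror image are
tangent at $z_*$, which is alternative~(i).

Suppose next that the limit is zero. Then $z_*=0$ and Lemma~\ref{L.blowup}
applies, which gives the bound on the velocity in (ii). Each limit $u_0$ is even in
$x$ and satisfies $\pa_xu_0\le0$ for $x>0$. By \eqref{mono}, $u$ is nondecreasing
along the axis, so it vanishes between $z_t$ and $0$. Hence $u_0$ is zero on the
lower half of the axis and nonnegative on the upper half. A positive sector must
then contain the upper half-axis, and by symmetry it can only be
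\[
V:=\{30^\circ<\arg z<150^\circ\}.
\]
If there is no positive sector, $u_0$ vanishes on the whole axis. A negative
sector would then lie on one side of the axis, so it would have a side in
$\{y>0\}$, contrary to~(b). Thus either $u_0\equiv0$ or $\{u_0>0\}=V$.

In the second case the sides of $V$ are limits of interfaces on which $E_1\ge y$,
so Proposition~\ref{P.curv} gives $u_0(i)\ge c$. Therefore the continuous function
$r^{-3/2}u(ir)$ has no limit points in $(0,c)$ as $r\to0$, and the same case occurs
for all the limits $u_0$. They cannot all vanish, by the last assertion of
Lemma~\ref{L.blowup}, because $u(it)>0$ for $t>0$. So $\{u_0>0\}=V$ for every
$u_0$.

The sides of $V$ consist of limit points of the rescaled curves, and by (c) there
are no other limit points in $\{y>0\}$. The part of $\Sc^+/r$ with $1/2\le y\le2$ is
connected, so all of it converges to a segment of the ray $\arg z=30^\circ$. In
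other words, $x/y\to\sqrt3$ on $\Sc^+$ as $y\downarrow0$. The upper fluid thus
fills a corner of $120^\circ$ above $z_*$, which is alternative~(ii). \qed

\begin{remark}\label{R.splat}
The curve $\Sc$ contains no segment of the axis $x=0$, so the contact is not a
splat. Indeed, take a point of such a segment with $y\ne0$ and $y>y_t$, and points
$z_k\in\Sc_k^+$ converging to it. We have $E_1(z_k)\to0$, since otherwise the
tangent disc of Proposition~\ref{P.curv} would contain $-\bar z_k\in\Sc_k$. So
$E_2=-y>0$ and $\theta=\pi/2$ on a subsegment, that is, $W^2=-iz$ there. By
analytic continuation this identity holds in the adjacent component of $\{u<0\}$.
That component cannot be bounded, so it contains $\{y<y_t\}$, where $W$ is bounded.
This is a contradiction. The same argument applies to the axis $x=\pi$.
\end{remark}

\end{document}
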